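\documentclass[10pt,a4paper]{amsart}

\usepackage{amsthm,amssymb,amsmath}

\def\leq{\leqslant}
\def\geq{\geqslant}

\newtheorem{myTheorem}{Theorem}
\newtheorem{myLemma}{Lemma}

\newcommand{\eq}[1]{Equation ({\bf \ref{#1}})}
\newcommand{\rf}[1]{{\bf \ref{#1}}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Domain walls and emptiness in the Lieb--Liniger gas]
{Domain walls and emptiness in the Lieb--Liniger gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the probability $P(R)$ that an interval of length $R$ contains
no particle in the ground state of the Lieb--Liniger Bose gas. For every
repulsive coupling and every density, we prove that
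$\log P(R) = -FR^2 + o(R^2)$, where $F$ is given by a linear integral
equation on the Fermi zone. We write $P(R)$ in terms of six-vertex domain
wall partition functions, and use the lattice form of these to bound the
growth of $P$ at complex $R$. A second argument bounds $P(R)$ by a constant
times $e^{-FR^2}$ at real $R$. The same constant $F$ occurs in both bounds,
and this forces the matching lower bound.
\end{abstract}
\maketitle
\setcounter{section}{-1}

%%%SEC00%%%
\section{Introduction}
\label{section-0}

The Bose gas with contact repulsion was solved by Lieb and Liniger in 1963
\cite{lieb.liniger}, and exact representations of its correlation functions
have been available since the 1980's \cite{korepin.dual, korepin.book}.
Extracting asymptotics from them with proof has been much harder. Large
deviations are particularly difficult, because the quantity of interest is
far smaller than the individual terms that represent it. The most basic
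large deviation is the formation of a long empty interval.

\subsection{The emptiness formation probability}
Take $N$ bosons on a ring of length $L$, with Hamiltonian
\begin{equation}
-\sum_{j=1}^N \partial_{x_j}^2 + 2c \sum_{j<k} \delta(x_j-x_k),
\qquad c>0
\end{equation}
Let $P_L(R)$ be the probability, in the ground state, that a given arc of
length $R$ is empty. The {\it emptiness formation probability}, EFP, is the
limit $P(R)$ of $P_L(R)$ as $L \to \infty$ and $N/L \to \bar\rho > 0$.
The density $\bar\rho$ fixes the {\it Fermi zone} $I=[-q,q]$ through
\begin{equation}
\label{lieb}
2\pi\rho(x) = 1 + \int_I K(x-y)\rho(y)\,dy,
\qquad
\int_I \rho = \bar\rho,
\qquad
K(x) = \frac{2c}{x^2+c^2}
\end{equation}
Write $|D|$ for the Fourier multiplier with symbol $|k|$. Let $w$ be the
function in $H^{1/2}(\RR)$ that vanishes outside $I$ and satisfies
\begin{equation}
\label{w-equation}
|D| \big( 1 - e^{-c|D|} \big) w = 1 \quad \text{in the interior of } I
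\end{equation}
We show in Section \rf{section-2} that $w$ exists and is unique. In position
space, the equation reads
\begin{equation}
\label{nu}
{\rm p.v.} \int_{\RR} \big( w(x)-w(y) \big) \nu(x-y)\,dy = 1,
\qquad
\nu(x) = \frac{c^2 (3x^2+c^2)}{\pi x^2 (x^2+c^2)^2}
\end{equation}

\begin{myTheorem}
\label{main}
For all $c>0$ and $\bar\rho>0$, the limit $P(R)$ exists, and
\begin{equation}
\label{main-limit}
\lim_{R \to \infty} \frac{\log P(R)}{R^2} = -F,
\qquad
F = \frac{1}{4\pi} \int_{-q}^{q} w(x)\,dx
\end{equation}
Moreover, with $\det_I$ the Fredholm determinant on $L^2(I)$,
\begin{equation}
\label{main-bound}
P(R) \leq \frac{e^{-FR^2}}{\det_I (1 - K/2\pi)}
\qquad \text{for all } R \geq 0
\end{equation}
\end{myTheorem}

\subsection{A brief history of emptiness in the Bose gas}
At $c=\infty$, the particles are distributed as free fermions and $P(R)$ is
the sine-kernel determinant. Its rate is $q^2/8$ \cite{dyson, widom.sine}.
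At finite $c$, Korepin's method of dual fields \cite{korepin.dual,
korepin.book} expresses $P(R)$ as the vacuum average of a Fredholm
determinant that depends on an auxiliary quantum field. Its, Korepin and
Waldron took up the large-$R$ problem in this form in 1995
\cite{its.korepin.waldron}. The obstacle is the average, which must be
controlled to an accuracy that is Gaussian in $R$.

Abanov described emptiness as an instanton of hydrodynamics in imaginary
time \cite{abanov}. This approach was applied to Bose liquids by Yeh and
Kamenev \cite{yeh.kamenev}, and to polytropic gases by Yeh, Gangardt and
Kamenev \cite{ygk}. The work closest to ours is very recent. A rate function
for the Lieb--Liniger gas is conjectured in \cite{abanov.conjecture}, and
Abanov and Khanikati give a hydrodynamic solution of the emptiness problem
in \cite{abanov.khanikati}. We have not compared \eq{main-limit} with the
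expressions in these two preprints, and we claim no priority for it as a
prediction. Our contribution is to establish the rate from the microscopic
model. We know of no earlier proof of such a formula at any finite $c$.

For the XXZ spin chain in zero field, where the Fermi zone is the whole line
and the rate is an explicit integral, see the predictions of \cite{kmst, klns}.
Crawford, Ng and Starr proved Gaussian upper and lower bounds for that chain,
with constants that do not match \cite{crawford.ng.starr}.

\subsection{Deleting lines}
Foda and Wheeler \cite{foda.wheeler}
delete lines from a six-vertex lattice whose partition function is known, and
evaluate what is left. The result, a {\it partial domain wall partition
function}, is at once a lattice sum with a free boundary, a determinant, and
a sum over partitions of the rapidities.

The EFP is a problem of the same kind. It is what is left of the norm of a
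Bethe state when a segment of length $R$ is deleted from the ring.
The determinant of \cite{foda.wheeler} with one line deleted
evaluates overlaps of Bethe wave functions. A sum over partitions separates
these overlaps into domain wall partition functions, DWPF's. Their lattice form,
with the boundary left free, shows that a DWPF with real rapidities has modulus
at most 1. This last bound turns out to be sharp at imaginary $R$.

\subsection{Outline of contents}
Section \rf{section-1} collects the known results that we use and the bound on
the DWPF. Section \rf{section-2} is about the constant $F$. In Section
\rf{section-3}, we express $P_L(R)$ as a Gaussian average of a determinant.
The identities in that section are due to Gaudin and Korepin, and we derive
them in the form that we need.

The estimates begin in Section \rf{section-4}, where we prove that $P$ is entire
and grows no faster than $\exp ( F (\im R)^2 + o(|R|^2) )$. In Section
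\rf{section-5}, we prove \eq{main-bound}. In Section \rf{section-6}, we show that
these two upper bounds imply \eq{main-limit}. Section \rf{section-7} contains
remarks.

\subsection{Glossary of frequently used notation}
We use $\la, \mu, A, B$ for finite sequences of rapidities, $\hat\la_j$ for
$\la$ without $\la_j$, and $\sum A$ for the sum of the entries of $A$. We set
\begin{equation}
h(a,b) = a-b+ic,
\qquad
f(a,b) = \frac{h(a,b)}{a-b},
\qquad
t(x) = \frac{i}{x} - \frac{i}{x+ic}
\end{equation}
so that $t(x)+t(-x) = -K(x)$. When an argument of $h$ or $f$ is a sequence,
a product over its entries is understood. Further,
\begin{equation}
\Delta\{\la\} = \prod_{j<k} (\la_k - \la_j),
\qquad
\cA\{\la\} = \prod_{j<k} \big( (\la_j-\la_k)^2 + c^2 \big)
\end{equation}
The pairing in $L^2(\RR)$ is $\langle \cdot,\cdot \rangle$. For a real measure
$\sigma$ of total mass zero and $y>0$, its {\it energy} is
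\begin{equation}
\label{energy}
\cE_y(\sigma) = - \iint \log |x-x'+iy| \, d\sigma(x) \, d\sigma(x')
= \pi \big\langle \sigma, |D|^{-1} e^{-y|D|} \sigma \big\rangle \geq 0
\end{equation}
Used as a measure, a sequence of real numbers stands for the sum of unit masses
at its entries. Constants $C$ may change from line to line. They depend only on
$c$, $\bar\rho$, the interval under consideration, and any indicated parameter.

%%%SEC01%%%
\section{Bethe wave functions and domain walls}
\label{section-1}

\subsection{Wave functions}
In the sector $x_1<\dots<x_N$, the Bethe wave function is
\begin{equation}
\label{wave}
\Phi_\la(x) = \sum_{\pi \in S_N} \prod_{j<k} f(\la_{\pi_j},\la_{\pi_k})
\prod_{j} e^{i\la_{\pi_j} x_j},
\qquad
\Psi_\la = \Delta\{\la\} \, \Phi_\la
\end{equation}
The function $\Psi_\la$ is antisymmetric in $\la$, and the coefficient of each
exponential in it is a polynomial of degree $N-1$ in each $\la_j$. For real $\la$,
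the complex conjugate of $\Phi_\la$ is $\Phi_{-\la}$. We write $\| \cdot \|_\ell$
for the $L^2$ norm on the simplex $0<x_1<\dots<x_N<\ell$.

\subsection{The ground state}
The ground state is $\Psi_\la$, where $\la$ is the unique real solution of
\cite{lieb.liniger, dorlas}
\begin{equation}
\label{bethe}
\xi(\la_j) = 2\pi \Big( j - \frac{N+1}{2} \Big),
\qquad
\xi(x) = Lx + \sum_{l=1}^N 2 \arctan \frac{x-\la_l}{c}
\end{equation}
By translation invariance,
\begin{equation}
\label{ratio}
P_L(R) = \| \Psi_\la \|_{L-R}^2 \big/ \| \Psi_\la \|_L^2
\end{equation}
The denominator is given by Gaudin's formula, proved by Korepin
\cite{korepin.norm},
\begin{equation}
\label{gaudin}
\| \Psi_\la \|_L^2 = \cA\{\la\}
\det \big( \xi'(\la_j) \delta_{jk} - K(\la_j-\la_k) \big)
\end{equation}

\subsection{The thermodynamic limit}
Since $\xi$ is odd and $\xi' \geq L$, the roots satisfy $|\la_j| \leq \pi N/L$.
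By \eq{bethe}, any weak limit point of $L^{-1}\sum_j \delta_{\la_j}$ is carried
by a symmetric interval and has a density there that solves \eq{lieb}. That
solution is unique \cite{lieb.liniger}. Hence $\xi'/L \to 2\pi\rho$ uniformly
on $I$, and $\sum_j \delta_{\la_j}/\xi'(\la_j)$ converges weakly to the measure
$dx/2\pi$ on $I$.

Suppose that continuous kernels $V_L$ converge locally uniformly to $V$.
Expanding in principal minors and using Hadamard's inequality, we obtain
\begin{equation}
\label{fredholm}
\det \Big( \delta_{jk} + \frac{V_L(\la_j,\la_k)}{\xi'(\la_k)} \Big)
\to {\det}_I \Big( 1 + \frac{V}{2\pi} \Big)
\end{equation}
The operator $K/2\pi$ has symbol $e^{-c|k|}$, so its restriction to $L^2(I)$
has norm less than 1, and $\det_I(1-K/2\pi)>0$.

\subsection{The Plancherel formula}
Let $G$ be square integrable on the sector $x_1<\dots<x_N$ of $\RR^N$, and let
$\widehat G(\mu) = \int \overline{\Psi_\mu} \, G$. For $c>0$, one has
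\cite{gaudin.closure, heckman.opdam}
\begin{equation}
\label{plancherel}
\int_{\mu_1<\dots<\mu_N} \frac{|\widehat G(\mu)|^2}{\cA\{\mu\}} \,
\frac{d^N \mu}{(2\pi)^N} = \| G \|^2
\end{equation}

\subsection{The domain wall partition function}
Consider $n$ horizontal lines with rapidities $\la_j$ that cross $n$ vertical
lines with rapidities $\mu_k$. The six vertex weights at a crossing are the
entries of
\begin{equation}
\mathsf{R}(x) = \frac{x + ic \, \mathsf{P}}{x+ic}, \qquad x = \la_j - \mu_k
\end{equation}
where $\mathsf{P}$ exchanges the factors of $\mathbb{C}^2 \otimes \mathbb{C}^2$.
These are the rational weights of \cite{foda.wheeler}, with rapidities rescaled
by $ic$. Izergin's formula \cite{izergin} for the DWPF is
\begin{equation}
\label{izergin}
Z(\la | \mu) = \frac{\det t(\la_j-\mu_k)}{\det \big( i/(\la_j-\mu_k) \big)}
\end{equation}

\subsection{Freeing the boundary}

\begin{myLemma}
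\label{unitarity}
If $|\im(\la_j-\mu_k)| \leq \epsilon \leq c/2$ for all $j$ and $k$, then
\begin{equation}
\big| \det t(\la_j-\mu_k) \big| \leq
\Big( \frac{c+\epsilon}{c-\epsilon} \Big)^{n^2}
\Big| \det \frac{1}{\la_j-\mu_k} \Big|
\end{equation}
\end{myLemma}

\begin{proof}
Keep the domain wall arrows on the left and lower boundaries, and leave the
other two boundaries free. The resulting partition functions are the components
of a vector, obtained by applying $n^2$ matrices $\mathsf{R}(\la_j-\mu_k)$ to a
unit basis vector. One of the components is $Z(\la|\mu)$. The matrix
$\mathsf{R}(x)$ is normal with eigenvalues $1$ and $(x-ic)/(x+ic)$, so its norm
is at most $(c+\epsilon)/(c-\epsilon)$. Now use \eq{izergin}.
\end{proof}

%%%SEC02%%%
\section{The rate $F$}
\label{section-2}

\subsection{Functions on the Fermi zone}
\label{chebyshev}
Let $\cH$ be the Hilbert space of real functions in $H^{1/2}(\RR)$ that vanish
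outside $I$, with $\|v\|_\cH^2 = \langle v,|D|v \rangle$. This is the Dirichlet
integral of the harmonic extension of $v$ to the upper half-plane. The function
\begin{equation}
\omega(z) = \big( z - \sqrt{z^2-q^2} \, \big)/q
\end{equation}
maps the upper half-plane conformally onto the lower half of the unit disc. It is
real on $\RR \setminus I$, and $\omega(q\cos\theta) = e^{-i\theta}$. On $I$, we
have $\re \omega^n = T_n(x/q)$, the Chebyshev polynomial.

By conformal invariance, the functions $v_n = -\im \omega^n \in \cH$, $n \geq 1$,
are orthogonal for the Dirichlet integral, with squared norms $\pi n/2$. The same
holds for the functions $\re \omega^n$. On $I$, we have
$|D|v_n = \partial_x T_n(x/q)$, a polynomial of degree $n-1$. The $v_n$ are
therefore complete in $\cH$.

Let $\alpha = \sum_{n \geq 0} a_n T_n(x/q)$ be real and analytic near $I$, and
define
\begin{equation}
\label{bracket}
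[\alpha]^2 = \frac{\pi}{2} \sum_{n \geq 1} n a_n^2
\end{equation}
This quantity has two other descriptions. First, it is the Dirichlet integral of
$\sum a_n \re \omega^n$, which is a harmonic extension of $\alpha$. Second,
$v = \sum_{n \geq 1} a_n v_n$ satisfies $|D|v = \alpha'$ on $I$, so for any
orthonormal basis $(e_n)$ of $\cH$,
\begin{equation}
\label{parseval}
[\alpha]^2 = \|v\|_\cH^2 = \sum_n \langle \alpha', e_n \rangle^2
\end{equation}

\subsection{A spectral formula for $F$}
Let $\cK$ be the positive operator on $\cH$ with quadratic form
$\langle v, |D|e^{-c|D|} v \rangle$. The convolution kernel of $|D|e^{-c|D|}$ is
\begin{equation}
\label{smooth-kernel}
\pi^{-1} \re \, (c-ix)^{-2}
\end{equation}
It is analytic near $\RR$, so the diagonal entries of $\cK$ in the basis $(v_n)$
decay exponentially, and $\cK$ is of trace class. From now on, $(e_n)$ is an
orthonormal basis of eigenvectors of $\cK$, with eigenvalues $\kappa_n$. Each
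$\kappa_n$ is less than 1, because $e^{-c|k|}<1$ for $k \neq 0$. By compactness,
$\|\cK\|<1$.

Since $|D| (q v_1) = 1$ on $I$, \eq{w-equation} says that $(1-\cK)w = q v_1$. It
has a unique solution, and
\begin{equation}
\label{spectral}
F = \frac{1}{4\pi} \big\langle w, |D|(1-e^{-c|D|}) w \big\rangle
= \frac{1}{4\pi} \sum_n \frac{m_n^2}{1-\kappa_n},
\qquad
m_n = \int_I e_n
\end{equation}

\subsection{Positivity of $w$}

\begin{myLemma}
\label{positive}
The function $w$ is continuous, non-negative, and lies in $H^{3/4}(\RR)$.
\end{myLemma}

\begin{proof}
On $I$, we have $|D|w = 1 + |D|e^{-c|D|}w$, and the right hand side is analytic
near $I$. So $w$ is a series in the $v_n$ with exponentially decaying
coefficients. It is thus $\sqrt{q^2-x^2}$ times an analytic function on $I$,
which gives the regularity.

The kernel $\nu$ in \eq{nu} is the sum of $1/(\pi x^2)$ and the kernel in
\eq{smooth-kernel}. Hence $w$ is the unique minimizer in $\cH$ of
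\[
\frac12 \iint \big( v(x)-v(y) \big)^2 \nu(x-y)\,dx\,dy - 2\int_I v
\]
Since $\nu>0$, replacing $v$ by $|v|$ does not increase this functional.
Therefore $w=|w|$.
\end{proof}

%%%SEC03%%%
\section{Overlaps in terms of domain walls}
\label{section-3}

\subsection{Overlaps on a half-line}
For two sequences of length $n$ with $\im \la_j > \im \mu_k$, let
\begin{equation}
J(\la|\mu) = \int_{0<x_1<\dots<x_n<\infty} \Phi_{-\mu}(x) \, \Phi_\la(x) \, d^n x
\end{equation}
This is a rational function, and we use it for all generic values of the
rapidities. Integrating over $x_1$ with the differences $x_j-x_1$ fixed gives
\begin{equation}
\label{J-recursion}
J(\la|\mu) = \frac{i}{\sum\la - \sum\mu} \sum_{j,k=1}^n
f(\la_j,\hat\la_j) \, f(\hat\mu_k,\mu_k) \, J(\hat\la_j | \hat\mu_k)
\end{equation}
with $J=1$ for $n=0$. We compare $J$ with the rescaled DWPF
\begin{equation}
\label{Y}
Y(\la|\mu) = c^{-n} f(\la,\mu) Z(\la|\mu)
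= \frac{h(\la,\mu) \det t(\la_j-\mu_k)}
{(ic)^n \, \Delta\{\la\} \Delta\{-\mu\}}
\end{equation}

\subsection{Deleting one line}
The sum over $j$ in \eq{J-recursion} places a particle at the end of the
half-line. The corresponding operation on $Y$ is to delete a line. The
determinant that appears is the partial domain wall determinant of
\cite{foda.wheeler}, in which one set of Izergin entries is replaced by ones.

\begin{myLemma}
\label{partial}
Let $\mu' = (\mu_1,\dots,\mu_{n-1})$, and let $D_k$ be the determinant of the
matrix $t(\la_j-\mu_l)$ with its $k$-th column replaced by ones. Then
\begin{equation}
\label{partial-eq}
\sum_{j=1}^n f(\la_j,\hat\la_j) \, Y(\hat\la_j | \mu')
= \frac{h(\la,\mu') \, D_n}{(ic)^{n-1} \Delta\{\la\} \Delta\{-\mu'\}}
\end{equation}
\end{myLemma}

\begin{proof}
We compute the limit of $i\mu_n Y(\la|\mu)$ as $\mu_n \to \infty$ in two ways.
Since $t(x) \sim -c/x^2$, the determinant in \eq{Y} gives the right hand side of
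\eq{partial-eq}. On the other hand, $Z(\la|\mu)$ is rational in $\mu_n$, vanishes
at infinity, and has only simple poles, at the points $\la_j+ic$. Reading the
residues from \eq{Y}, we find
\[
\frac{Y(\la|\mu)}{f(\la,\mu_n)} = \sum_{j=1}^n
\frac{i f(\la_j,\hat\la_j) \, Y(\hat\la_j|\mu')}{\la_j-\mu_n+ic}
\]
As $f(\la,\mu_n) \to 1$, this gives the left hand side.
\end{proof}

\subsection{The half-line overlap is a DWPF}
The following identity goes back to Gaudin \cite{gaudin.book}.

\begin{myLemma}
\label{half-line}
$J(\la|\mu) = Y(\la|\mu)$.
\end{myLemma}

\begin{proof}
We check that $Y$ satisfies \eq{J-recursion}. Put
$r(x) = \prod_l (x-\mu_l)/(x-\la_l)$. Applying Lemma \rf{partial} with
$\mu' = \hat\mu_k$ for each $k$, the double sum in \eq{J-recursion}, with $Y$ in
place of $J$, becomes
\[
Y(\la|\mu) \sum_{k=1}^n r(\mu_k - ic) \, z_k,
\qquad
z_k = \frac{D_k}{\det t(\la_j-\mu_l)}
\]
By Cramer's rule, $\sum_k t(\la_j-\mu_k) z_k = 1$ for each $j$. Let $\gamma_j$ be
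the residue of $r$ at $\la_j$. The residues of $r(x)t(x-\mu_k)$ add up to zero,
so $r(\mu_k-ic) = -i \sum_j \gamma_j t(\la_j-\mu_k)$. The sum over $k$ is therefore
$-i\sum_j \gamma_j = -i ( \sum\la - \sum\mu )$, as required.
\end{proof}

\subsection{Overlaps on a segment as sums over partitions}
The integral of a generic exponential over a simplex is the sum of its
analytically continued integrals over the tangent cones at the vertices
\cite{brion}. For the simplex $0<x_1<\dots<x_N<\ell$, these cones are
\[
0<x_1<\dots<x_k, \qquad x_{k+1}<\dots<x_N<\ell, \qquad 0 \leq k \leq N
\]
Apply this to each term of $\Phi_{-\mu}\Phi_\la$, and note that
$\Phi_\la(-x_n,\dots,-x_1) = \Phi_{-\la}(x_1,\dots,x_n)$. The result is Korepin's
formula \cite{korepin.norm},
\begin{equation}
\label{korepin}
\int \Phi_{-\mu} \Phi_\la = \sum_{A,B} e^{i\ell(\sum A - \sum B)}
f(\bar A, A) \, f(B,\bar B) \, Y(\bar A|\bar B) \, Y(B|A)
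\end{equation}
The integral is over the simplex. The sum is over subsequences $A \subset \la$
and $B \subset \mu$ of equal length, and $\bar A$, $\bar B$ are their complements.

Insert \eq{Y}. Let $\pm$ be the product of the signs of the permutations that sort
$\la$ into $(\bar A,A)$ and $\mu$ into $(\bar B,B)$. The Vandermonde factors cancel,
and for generic real $\la$ and $\mu$ we obtain
\begin{multline}
\label{partitions}
\int \overline{\Psi_\mu} \, \Psi_\la = \frac{(-1)^{N(N-1)/2}}{(ic)^N}
\sum_{A,B} \pm \det t(\bar A - \bar B) \, \det t(B-A) \\
\times e^{i\ell(\sum A - \sum B)} \,
h(\bar A,A) \, h(B,\bar B) \, h(\bar A,\bar B) \, h(B,A)
\end{multline}
Here $\det t(B-A)$ has entries $t(b-a)$, $b \in B$, $a \in A$. The product of the
four factors $h$ equals
\begin{equation}
\label{four-h}
h(\la,\mu) \, \frac{h(\la,A)}{h(A,\mu)} \, \frac{h(B,\mu)}{h(\la,B)} \,
\frac{h(A,B) h(B,A)}{h(A,A) h(B,B)}
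\end{equation}
and the last fraction is $\exp \cE_c(A-B)$, where $A-B$ is now a signed measure.

\subsection{The dual field as a Gaussian process}
Let $W_1$ and $W_2$ be independent Brownian motions, and define
\begin{equation}
\phi(x) = \int_0^\infty \sqrt{\frac{2e^{-ck}}{k}} \,
\Big( (\cos kx - 1)\,dW_1(k) + \sin kx \, dW_2(k) \Big)
\end{equation}
This is a centred Gaussian process, real on $\RR$ and analytic for $|\im x|<c/2$.
By Fernique's theorem, its supremum on a compact subset of this strip has Gaussian
tails. For a compactly supported real measure $\sigma$ of mass zero,
\begin{equation}
\label{variance}
{\rm Var} \int \phi \, d\sigma = 2\cE_c(\sigma),
\qquad
\EE \exp \int \phi \, d\sigma = \exp \cE_c(\sigma)
\end{equation}
The process $\phi$ plays the role of Korepin's dual field \cite{korepin.dual}. It
is essential below that it is real, so that $\EE$ is an ordinary expectation.

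\subsection{The EFP as an averaged determinant}
For a smooth function $\chi$, let
\begin{equation}
V_\chi(x,y) = t(x-y) + t(y-x) \, e^{\chi(x)-\chi(y)}
\end{equation}
The pole at $x=y$ cancels, and $V_\chi(x,x) = -K(0) - i\chi'(x)$.

\begin{myLemma}
\label{dual}
Let $\la$ solve \eq{bethe}, let $0 \leq R<L$, and put $\chi(x) = \phi(x) - iRx$.
Then
\begin{equation}
\label{dual-eq}
P_L(R) = \frac{\EE \det \big( \delta_{jk} + V_\chi(\la_j,\la_k)/\xi'(\la_k) \big)}
{\det \big( \delta_{jk} - K(\la_j-\la_k)/\xi'(\la_k) \big)}
\end{equation}
\end{myLemma}

\begin{proof}
Take $\ell=L-R$, and use \eq{variance} for the last fraction in \eq{four-h}. Under
the expectation, the sum in \eq{partitions} is the Laplace expansion of the
determinant of a sum of two matrices. Thus
\[
\int \overline{\Psi_\mu} \, \Psi_\la =
\frac{(-1)^{N(N-1)/2}}{(ic)^N} \, h(\la,\mu) \, \EE \det V_\eta(\la_j,\mu_k),
\qquad
e^{\eta(x)} = e^{\phi(x)+i\ell x} \, \frac{h(\la,x)}{h(x,\mu)}
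\]
Let $\mu \to \la$, using dominated convergence. The prefactor tends to
$\cA\{\la\}$, and $\eta$ tends to $\chi+i\xi$. By \eq{bethe}, $e^{i\xi(\la_j)}$ does
not depend on $j$, so
$V_\eta(\la_j,\la_k) = \xi'(\la_j)\delta_{jk} + V_\chi(\la_j,\la_k)$. Dividing by
\eq{gaudin} completes the proof.
\end{proof}

The right hand side of \eq{dual-eq} is an entire function of $R$. We use it to
define $P_L(R)$ for complex $R$.

%%%SEC04%%%
\section{Intervals of complex length}
\label{section-4}

\subsection{A bound on all minors}
In this subsection and the next, $I=[-q,q]$ may be any symmetric interval. Let
$\Omega$ be the set of complex numbers within distance $c/4$ of $I$.

\begin{myLemma}
\label{minors}
Let $\chi$ be analytic near $\Omega$. Put $M = 2+\sup_\Omega |\chi|$, and let
$\alpha$ be the real part of $\chi$ on $I$. For all $n$ and all
$x_1,\dots,x_n \in I$,
\begin{equation}
\big| \det V_\chi(x_j,x_k) \big| \leq
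\exp \Big( \frac{[\alpha]^2}{4\pi} + CM\log M \Big)
\end{equation}
\end{myLemma}

\begin{proof}
We treat large and small $n$ separately.

\smallskip
\noindent {\bf 1. Large minors.}
For $y \in I$, the function $V_\chi(\cdot,y)$ is analytic on $\Omega$. It is bounded
by $Ce^{2M}$ on the boundary of $\Omega$, hence inside. Its Chebyshev coefficients on
$I$ are therefore bounded by $Ce^{2M}r^m$, where $m$ is the degree and $r<1$ depends
only on $c$ and $q$. The Cauchy--Binet formula and Hadamard's inequality give
\[
\big| \det V_\chi(x_j,x_k) \big| \leq \big( Cn e^{2M} \big)^n \, r^{n(n-1)/2}
\]
This is at most 1 when $n \geq C_1 M$, for a suitable constant $C_1$.

\smallskip
\noindent {\bf 2. Separating the two sets of rapidities.}
Suppose that $n \leq C_1 M$. Put $\epsilon = c/(8M^2)$ and
$g(z) = \det V_\chi(x_j,x_k+z)$, which is analytic for $|z| \leq \epsilon$. Fix $z$
with $|z|=\epsilon$ and $y = |\im z|>0$. The Laplace expansion writes $g(z)$ as a
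sum of at most $4^n$ terms
\begin{equation}
\label{term}
\pm \det t(\bar A - \bar B - z) \, \det t(B+z-A) \,
\exp \Big( \sum_{a \in A} \chi(a) - \sum_{b \in B} \chi(b+z) \Big)
\end{equation}
where $A$ and $B$ are subsequences of $(x_1,\dots,x_n)$ of equal length.

Since $n^2\epsilon \leq C$, Lemma \rf{unitarity} bounds each of the two determinants
by a constant times a Cauchy determinant. In Cauchy's product formula, enlarge each
factor $|x_j-x_k|$ of the numerator to $|x_j-x_k+iy|$. The modulus of the term in
\eq{term} is then at most
\begin{equation}
\label{term-bound}
C y^{-n} \exp \Big( S - \tfrac12 \cE_y(\sigma_1) - \tfrac12 \cE_y(\sigma_2) \Big),
\qquad
S = \sum_{a \in A} \alpha(a) - \sum_{b \in B} \alpha(b)
\end{equation}
Here $\sigma_1$ has unit positive masses at the points of $A$ and unit negative masses
at the points of $B+\re z$, and $\sigma_2$ is defined in the same way from $\bar A$
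and $\bar B$. We used $|\chi(b+z)-\chi(b)| \leq CM\epsilon$.

\smallskip
\noindent {\bf 3. The energy inequality.}
Let $u = \sum a_m \re \omega^m$ be the harmonic extension of $\alpha$ from Subsection
\rf{chebyshev}. We have $|a_m| \leq 2Mr^m$, and $\omega$ is H\"older continuous with
exponent $1/2$ in the closed upper half-plane. So for $x \in I$ and $|s| \leq \epsilon$,
\[
\big| u(x+s+iy/2) - \alpha(x) \big| \leq CM\sqrt{\epsilon} \leq C
\]
Put $\tilde\sigma_i = e^{-y|D|/2}\sigma_i$. Poisson's formula gives
$S = \langle u,\tilde\sigma_1 \rangle + O(n)$. Since $S$ changes sign when $A$ and $B$
are replaced by their complements, we also have
$S = -\langle u,\tilde\sigma_2 \rangle + O(n)$. By the Cauchy--Schwarz inequality and
\eq{energy},
\[
|\langle u,\tilde\sigma_i \rangle| \leq \frac{[\alpha]^2}{4\pi}
+ \pi \langle \tilde\sigma_i, |D|^{-1} \tilde\sigma_i \rangle
= \frac{[\alpha]^2}{4\pi} + \cE_y(\sigma_i)
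\]
Averaging over $i=1,2$, the exponent in \eq{term-bound} is at most
$[\alpha]^2/4\pi + Cn$.

\smallskip
\noindent {\bf 4. Returning to $z=0$.}
We have shown that
\[
\log |g(\epsilon e^{i\theta})| \leq \frac{[\alpha]^2}{4\pi}
+ n \log \frac{C}{\epsilon |\sin\theta|}
\]
Since $\log|g|$ is subharmonic, $\log|g(0)|$ is at most the average of the right hand
side over $\theta$. With $n \leq C_1M$ and $\epsilon = c/(8M^2)$, this proves the lemma.
\end{proof}

\subsection{Averaging over the field}
Take $\chi = \phi - iRx$ with $R$ complex, so that $\alpha = \phi + bx$ with
$b = \im R$. By \eq{variance}, the random variables $\langle \phi',e_n \rangle$ are
independent centred Gaussians with variances $2\pi\kappa_n$. From \eq{parseval}, for
$1<p<1/\|\cK\|$,
\begin{equation}
\label{gaussian}
\EE \exp \frac{p[\alpha]^2}{4\pi} = \prod_n (1-p\kappa_n)^{-1/2} \,
\exp \Big( \frac{p \, b^2}{4\pi} \sum_n \frac{m_n^2}{1-p\kappa_n} \Big)
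\end{equation}
The product converges because $\cK$ is of trace class. Also
$M \leq C(1+|R|+\sup_\Omega|\phi|)$ and $M\log M \leq CM^{3/2}$. H\"older's inequality
and the Gaussian tails of $\sup_\Omega |\phi|$ now give
\begin{equation}
\label{averaged}
\EE \exp \Big( \frac{[\alpha]^2}{4\pi} + CM\log M \Big) \leq
\exp \Big( F_p \, b^2 + C_p (1+|R|)^{3/2} \Big)
\end{equation}
where $F_p = (4\pi)^{-1} \sum_n m_n^2/(1-p\kappa_n)$. By \eq{spectral}, $F_p \to F$ as
$p \downarrow 1$.

\subsection{The growth of $P$}

\begin{myLemma}
\label{growth}
The functions $P_L$ converge locally uniformly to an entire function $P$. As
$|R| \to \infty$, uniformly in the argument of $R$,
\begin{equation}
\label{growth-eq}
\log |P(R)| \leq F (\im R)^2 + o(|R|^2)
\end{equation}
\end{myLemma}

\begin{proof}
Expand the determinant in the numerator of \eq{dual-eq} in principal minors. The total
weight of the minors of size $n$ is at most $(N/L)^n/n!$, because $\xi' \geq L$. Apply
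Lemma \rf{minors} on a fixed interval that contains all the roots for all large $L$. It
bounds the determinant by a random variable that does not depend on $L$. By
\eq{averaged}, this variable is integrable, locally uniformly in $R$. \eq{fredholm} and
dominated convergence give
\begin{equation}
\label{P-formula}
P_L(R) \to P(R) = \frac{\EE \det_I (1+V_\chi/2\pi)}{\det_I(1-K/2\pi)}
\end{equation}
The convergence is locally uniform by Vitali's theorem.

Now apply Lemma \rf{minors} and \eq{averaged} on the Fermi zone itself, to the Fredholm
series in \eq{P-formula}. We obtain
$\log|P(R)| \leq F_p (\im R)^2 + C_p(1+|R|)^{3/2}$ for all $p$ close to 1, which implies
\eq{growth-eq}.
\end{proof}

%%%SEC05%%%
\section{Intervals of real length}
\label{section-5}

At real $R$, the average in \eq{P-formula} is small only because of cancellations. We
therefore return to \eq{ratio}, and bound the norm by comparison with free fermions.

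\subsection{Comparison with a free determinant}
Fix $0<\ell<L$ and numbers $s_1,\dots,s_N \geq 0$, to be chosen later. Let $\tau$ be the
sum of the $N$ Cauchy probability measures with centres $\la_l$ and widths $s_l$, where
width zero means a point mass. Define
\begin{equation}
\vartheta(x) = \frac{\ell x}{2} + \sum_{l=1}^N \arctan \frac{x-\la_l}{c+s_l}
\end{equation}

\begin{myLemma}
\label{comparison}
With diagonal entries defined by continuity,
\begin{equation}
\label{comparison-eq}
\|\Psi_\la\|_\ell^2 \leq \cA\{\la\} \, e^{\cE_c(\la-\tau)}
\det \Big( \frac{2\sin(\vartheta(\la_j)-\vartheta(\la_k))}{\la_j-\la_k} \Big)
\end{equation}
\end{myLemma}

\begin{proof}
Let $E(z) = e^{-i\ell z/2} \prod_l (z-\la_l+i(c+s_l))$. Its zeros lie in the lower
half-plane. Consider the entire functions $g$ such that $g(z)/E(z)$ and
$\overline{g(\bar z)}/E(z)$ both lie in the Hardy space of the upper half-plane. With
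squared norm $\int_\RR |g/E|^2$, they form the de Branges space $\cH(E)$
\cite{de.branges}. Its reproducing kernel at real points is
\[
k_E(x,y) = |E(x)E(y)| \, \frac{\sin(\vartheta(x)-\vartheta(y))}{\pi(x-y)}
\]

Let $G$ be the restriction of $\Psi_\la$ to $-\ell/2<x_1<\dots<x_N<\ell/2$, extended by
zero. Then $\widehat G(\la) = \|G\|^2 = \|\Psi_\la\|_\ell^2$. The transform $\widehat G$
is antisymmetric. By \eq{wave}, it is a finite sum of polynomials, of degree at most
$N-1$ in each variable, times Fourier transforms of $L^2$ functions on
$[-\ell/2,\ell/2]^N$. It therefore belongs to the $N$-th exterior power of $\cH(E)$. The
reproducing property and the Cauchy--Schwarz inequality give
\begin{equation}
\label{reproducing}
\|G\|^4 \leq \det k_E(\la_j,\la_k)
\int_{\mu_1<\dots<\mu_N} \frac{|\widehat G(\mu)|^2}{\prod_j |E(\mu_j)|^2} \, d^N\mu
\end{equation}

For real $x$, we have $\log|E(x)| = \int \log|x-y+ic| \, d\tau(y)$. Expanding the energy
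of $\mu-\tau$ shows that, for all real $\mu$,
\begin{equation}
\label{tangent}
\prod_j |E(\mu_j)|^2 = C_0 \, \cA\{\mu\} \, e^{\cE_c(\mu-\tau)}
\end{equation}
where $C_0 = c^N \exp \iint \log|x-y+ic| \, d\tau \, d\tau$ does not depend on $\mu$.
Since $\cE_c \geq 0$, \eq{plancherel} bounds the integral in \eq{reproducing} by
$(2\pi)^N \|G\|^2/C_0$. Using \eq{tangent} at $\mu=\la$ in $\det k_E(\la_j,\la_k)$, we
obtain \eq{comparison-eq}.
\end{proof}

\subsection{The thermodynamic limit of the comparison}
Fix $R \geq 0$, take $\ell=L-R$, and choose
\begin{equation}
s_l = R \, w(\la_l)/\xi'(\la_l)
\end{equation}
By Lemma \rf{positive}, $0 \leq s_l \leq C_R/L$, and $\sum_l s_l \delta_{\la_l}$ converges
weakly to $R w(x) dx/2\pi$. Writing $U_y(x) = \log|x+iy|$, we have
\[
\cE_c(\la-\tau) = -\sum_{l,m}
\big( U_c - U_{c+s_l} - U_{c+s_m} + U_{c+s_l+s_m} \big)(\la_l-\la_m)
\]
Now $-\partial_c^2 U_c(x) = \re\,(c-ix)^{-2}$, so Taylor's formula and
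\eq{smooth-kernel} give
\begin{equation}
\label{energy-limit}
\cE_c(\la-\tau) \to \frac{R^2}{4\pi} \big\langle w, |D|e^{-c|D|} w \big\rangle
\end{equation}
In the same way, $\psi_L = \xi-2\vartheta$ converges locally uniformly, together with its
derivatives, to
\[
\psi(x) = Rx + \frac{R}{\pi} \int_I \frac{x-y}{(x-y)^2+c^2} \, w(y)\,dy
\]
By \eq{w-equation},
\begin{equation}
\label{psi}
\psi' = R + R|D|e^{-c|D|}w = R|D|w \quad \text{on } I
\end{equation}

For a real function $\psi$, define the generalized sine kernel
\begin{equation}
S_\psi(x,y) = \frac{\sin \frac12 (\psi(x)-\psi(y))}{\pi(x-y)}
\end{equation}
By \eq{bethe}, the entries of the determinant in \eq{comparison-eq} are
$(-1)^{j-k}$ times $\xi'(\la_j)\delta_{jk} - 2\pi S_{\psi_L}(\la_j,\la_k)$. The signs do
not affect the determinant. Divide \eq{comparison-eq} by \eq{gaudin}, and use
\eq{fredholm} and \eq{energy-limit}. The result is
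\begin{equation}
\label{half-way}
P(R) \leq \frac{\det_I(1-S_\psi)}{\det_I(1-K/2\pi)}
\exp \Big( \frac{R^2}{4\pi} \big\langle w, |D|e^{-c|D|} w \big\rangle \Big)
\end{equation}

\subsection{A bound on generalized sine determinants}
Let $\tilde u$ denote the Hilbert transform of $u$, so that $\tilde u' = |D|u$ and
$u+i\tilde u$ extends analytically to the upper half-plane. The next argument is in the
spirit of the operator proofs of the strong Szeg\H{o} theorem \cite{widom.block}.

\begin{myLemma}
\label{sine}
Let $u \in H^{3/4}(\RR)$ be non-negative and vanish outside $I$. Suppose that $\psi$ is
smooth on $I$ and that $\psi-2\tilde u$ is constant there. Then
\begin{equation}
{\det}_I (1-S_\psi) \leq \exp \big( -\langle u,|D|u \rangle/\pi \big)
\end{equation}
\end{myLemma}

\begin{proof}
Assume first that $u$ is smooth on $\RR$, and take $\psi=2\tilde u$ on the whole line. Let
$\Pi_\pm$ be the projections on positive and negative frequencies. The function
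$g = e^{u+i\tilde u}$ and its inverse are bounded and analytic in the upper half-plane.
Comparing kernels, we see that on $L^2(\RR)$,
\[
X := 1 - S_\psi
= e^{i\tilde u} \Pi_+ e^{-i\tilde u} + e^{-i\tilde u} \Pi_- e^{i\tilde u}
= e^{-u} \big( g \Pi_+ \bar g + \bar g \Pi_- g \big) e^{-u}
\]
Multiplication by $g^{\pm1}$ preserves the range of $\Pi_+$, and multiplication by
$\bar g^{\pm1}$ preserves the range of $\Pi_-$. So the operator in brackets is block
diagonal, and its blocks are inverted by $\Pi_\pm |g|^{-2} \Pi_\pm$. With $a=e^{-2u}$,
\begin{equation}
\label{X-inverse}
X^{-1} = e^{u} \big( \Pi_+ a \Pi_+ + \Pi_- a \Pi_- \big) e^{u}
\end{equation}
Since $a-1$ is smooth with compact support, the operators $\Pi_\pm a \Pi_\mp$ are of trace
class, and so is $X^{-1}-1$.

Outside $I$ we have $u=0$, and everywhere $0<a \leq 1$. Hence the compression of $X^{-1}$
to $L^2(\RR \setminus I)$ lies between 0 and 1. Jacobi's identity for complementary minors
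gives
\[
{\det}_I X = \det X \cdot {\det}_{\RR \setminus I} X^{-1} \leq \det X
\]
Put $W(a) = \Pi_+ a \Pi_+$, acting on the range of $\Pi_+$. By \eq{X-inverse}, $X$ is
similar to $(\Pi_+ a \Pi_+ + \Pi_- a \Pi_-)^{-1} a$. The Schur complement of the lower
block of $a$ is $W(a^{-1})^{-1}$, so $\det X = 1/\det ( W(a^{-1})W(a) )$. Widom's formula
\cite{widom.block}, transferred from the circle to the line, states that
\[
\det \big( W(a^{-1})W(a) \big) =
\exp \Big( \frac{1}{4\pi} \langle \log a, |D| \log a \rangle \Big)
\]
This proves the lemma for smooth $u$.

In general, dilate and mollify $u$ to obtain smooth $u_m \geq 0$, supported in $I$, that
converge to $u$ in $H^{3/4}$. Then $\tilde u_m \to \tilde u$ both uniformly and in
$H^{1/2}$. The second convergence implies that $S_{2\tilde u_m} \to S_\psi$ in the
Hilbert--Schmidt norm on $L^2(I)$. The first implies that the traces converge, since the
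trace of $S_\psi$ on $L^2(I)$ is $(\psi(q)-\psi(-q))/2\pi$. Therefore the Fredholm
determinants converge.
\end{proof}

\subsection{The upper bound}
By Lemma \rf{positive} and \eq{psi}, Lemma \rf{sine} applies with $u=Rw/2$. Substituting
in \eq{half-way}, the total exponent is
\[
-\frac{R^2}{4\pi} \big\langle w, |D|(1-e^{-c|D|}) w \big\rangle = -FR^2
\]
by \eq{spectral}. This proves \eq{main-bound}.

%%%SEC06%%%
\section{The two upper bounds give the lower bound}
\label{section-6}

\subsection{Removing the Gaussian}
Put $Q(z) = P(z)e^{Fz^2}$. This function is entire and real on the real axis. By
\eq{main-bound}, it is bounded on the positive real axis, and by Lemma \rf{growth},
\begin{equation}
\label{Q-growth}
\log|Q(z)| \leq F(\re z)^2 + o(|z|^2)
\end{equation}
Here we use the fact that the same constant $F$ appears in both bounds.

\begin{myLemma}
\label{PL}
For each $\eta>0$ there is $C_\eta \geq 0$ such that
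$\log|Q(z)| \leq \eta|z|^2 + C_\eta$ whenever $\re z \geq 0$.
\end{myLemma}

\begin{proof}
By symmetry, we may assume that $\im z \geq 0$. Fix a small $\epsilon>0$, and put
$\beta = F\tan\epsilon$. On the ray $\arg z = \pi/2-\epsilon$, we have
$\beta \im z^2 = 2F(\re z)^2$. By \eq{Q-growth}, $Q(z)e^{i\beta z^2}$ is bounded on this
ray. It is also bounded on the positive real axis, and it has order at most 2. The angle
between the two rays is less than $\pi/2$, so the Phragm\'en--Lindel\"of theorem bounds it
in the whole sector. There, $\log|Q(z)| \leq \beta|z|^2 + C_\epsilon$.

In the remaining sector, \eq{Q-growth} gives
$\log|Q(z)| \leq (F\sin^2\epsilon + o(1))|z|^2$. Taking $\epsilon$ small proves the lemma.
\end{proof}

\subsection{Proof of Theorem \rf{main}}
Lemma \rf{growth} shows that $P$ exists, and \eq{main-bound} was proved in Section
\rf{section-5}. It remains to exclude a decay faster than $e^{-FR^2}$ along a sequence.
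Suppose that $\delta>0$ and $R_n \to \infty$ satisfy
$P(R_n) \leq \exp(-(F+2\delta)R_n^2)$. Choose $b>1$ with $Fb^2 \leq F+\delta$. Since $P$
is non-increasing on the positive axis,
\begin{equation}
\label{slit}
\log Q(R) \leq -\delta R_n^2 \qquad \text{for } R_n \leq R \leq bR_n
\end{equation}

Let $\mathcal D$ be the half-disc $\{ \re z>0, \ |z|<2b \}$ with the segment $[1,b]$
removed. Let $h_1$ be the harmonic function in $\mathcal D$ with boundary values $|z|^2$,
and let $h_2$ be the harmonic measure of the segment. By Lemma \rf{PL}, \eq{slit} and the
maximum principle,
\begin{equation}
\label{two-constants}
\log|Q(R_n z)| \leq C_\eta + R_n^2 \big( \eta \, h_1(z) - \delta \, h_2(z) \big),
\qquad z \in \mathcal D
\end{equation}
Both $h_1+\re z^2$ and $h_2$ vanish on the imaginary axis, so they extend harmonically
across it near 0. Moreover, $h_2>0$ in $\mathcal D$. Hence there is a constant $C_2$,
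depending only on $b$, such that $h_1(x) \leq C_2x$ and $h_2(x) \geq x/C_2$ for small
$x>0$.

Since $P(0)=1$, there is $x_0>0$ with $Q(x_0)>0$. Take $\eta = \delta/(2C_2^2)$ and
$z = x_0/R_n$ in \eq{two-constants}. For large $n$,
\[
\log Q(x_0) \leq C_\eta - \frac{\delta x_0}{2C_2} \, R_n
\]
The right hand side tends to $-\infty$, which is a contradiction. Therefore
$\liminf R^{-2}\log P(R) \geq -F$. Together with \eq{main-bound}, this proves
\eq{main-limit}.
\hfill$\square$

%%%SEC07%%%
\section{Remarks}
\label{section-7}

\subsection{Summary of results}
We determined the Gaussian decay rate of the EFP of the Lieb--Liniger ground state at
every coupling and density, and gave an upper bound with this rate that holds for all
$R$. Along the way, we showed that the dual-field expression in \eq{P-formula} is an
absolutely convergent Gaussian integral that defines an entire function. The proof uses no
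hydrodynamic assumption and no saddle-point approximation.

\subsection{Computing the rate}
The Fourier transform of $v_n$ is $\pi n J_n(qk)/k$ up to a phase, where $J_n$ is the
Bessel function. Among the $v_n$, only $v_1$ has a non-zero integral. Thus
\begin{equation}
F = \frac{q^2}{8} \big[ (1-\mathsf{K})^{-1} \big]_{11},
\qquad
\mathsf{K}_{mn} = 2\sqrt{mn} \int_0^\infty J_m(k) J_n(k) \, e^{-ck/q} \, \frac{dk}{k}
\end{equation}
where $m$ and $n$ run over the odd positive integers.

\subsection{Strong and weak coupling}
As $c/q \to \infty$, we obtain $F = \frac{q^2}{8} \big( 1 + \frac{q^2}{2c^2} + \cdots \big)$
and $q \to \pi\bar\rho$, in agreement with the sine-kernel rate.

As $c \downarrow 0$ at fixed $q$, the symbol $|k|(1-e^{-c|k|})/c$ increases to $k^2$. The
function $cw$ then tends to $(q^2-x^2)/2$ on $I$, and $F \sim q^3/(6\pi c)$. With the
weak-coupling relation $q^2 \sim 4c\bar\rho$ of \cite{lieb.liniger}, this becomes
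\begin{equation}
FR^2 \sim \frac{16}{3\pi} \, c^{1/2} \bar\rho^{\,3/2} \Big( \frac{R}{2} \Big)^2
\end{equation}
The coefficient $16/3\pi$ is the hydrodynamic value for polytropic index 2 \cite{ygk}.

\subsection{Subleading terms}
Theorem \rf{main} concerns the leading term of $\log P(R)$. \eq{main-bound} shows that the
correction is bounded above, but our lower bound on it is only $-o(R^2)$. At $c=\infty$, the
correction is $-\frac14\log R + O(1)$. We do not determine it at finite $c$.

\end{document}
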